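\documentclass[reqno,oneside,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{thm-M}{\medskip\noindent{\bf Main Theorem.}\it }{\medskip}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\s{\mathfrak{s}}
\def\Aut{{\sf{Aut}}}
\def\Mod{{\sf{Mod}}}
\def\Hom{{\sf{Hom}}}
\def\End{{\sf{End}}}
\def\Sym{{\sf{Sym}}}
\def\GL{{\sf{GL}}}
\def\SL{{\sf{SL}}}
\def\PGL{{\sf{PGL}}}
\def\PML{{\mathcal{PML}}}
\def\tr{{\sf{tr}}}
\def\sr{{\sf{sr}}}
\def\pr{{\mathrm{pr}}}
\def\dd{{\mathrm{d}}}

\numberwithin{equation}{section}

\begin{document}

\title[Dynamics on character varieties]
{Dynamics on character varieties: stationary measures are unitary}
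\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a closed surface of genus $g$. Its mapping class group acts on the variety of characters of $\pi_1(\Sigma)$ in $\GL_n(\C)$. We prove that, if $g$ is large with respect to $n$, every stationary probability measure for this action is supported on the compact set of unitary characters. For $n=2$, any genus $g\geq 2$ works. No moment condition is imposed on the random walk.
\vspace{0.15cm}

\noindent{\sc{R\'esum\'e.}} Le groupe modulaire d'une surface ferm\'ee de genre $g$ agit sur la vari\'et\'e des caract\`eres dans $\GL_n(\C)$. Si $g$ est grand devant $n$, nous montrons que toute mesure de probabilit\'e stationnaire est port\'ee par les caract\`eres unitaires.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Representations}
Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$ and let $\pi$ be its fundamental group. For a complex reductive group $G$, set $\chi(\pi;G)=\Hom(\pi;G)/\!\!/G$. The points of the affine variety
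\begin{equation}
\chi_n=\chi(\pi;\GL_n(\C))
\end{equation}
are the conjugacy classes of semisimple representations of rank $n$. A representation is {\bf{bounded}} if its image is relatively compact. The bounded representations, which are those conjugate into the unitary group, form a compact subset $\chi_n^u\subset\chi_n$.

The mapping class group $\Mod(\Sigma)$ is the quotient of the group $\Aut^+(\pi)$ of orientation preserving automorphisms by the inner ones. It acts on $\chi(\pi;G)$ by $f\cdot\rho=\rho\circ f^{-1}$, and it preserves $\chi_n^u$.

\subsection{Random dynamics}
A probability measure $\mu$ on $\Mod(\Sigma)$ will be called {\bf{admissible}} if the semigroup generated by its support is a finite index subgroup $\Gamma$ of $\Mod(\Sigma)$. We equip $\Omega=\Gamma^\N$ with $\mu^\N$ and write $f^k_\omega=f_{k-1}\cdots f_0$ for $\omega=(f_i)\in\Omega$. A measure $\nu$ is $\mu$-stationary if $\sum_f\mu(f)f_*\nu=\nu$.

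Cantat, Dupont and Martin-Baillon classified the stationary measures on the relative $\SL_2(\C)$-character varieties of the four punctured sphere~\cite{CDM1}. Their proof has two halves. The first one shows that stationary measures live on the compact part of the variety; it relies on explicit formulas for the Vieta involutions near the triangle at infinity. The second one is a measure rigidity argument on that compact part. We establish the first half for closed surfaces and representations of arbitrary rank.

\begin{thm-M}-- For every $n\geq 1$ there is an integer $g(n)$, with $g(1)=g(2)=2$, such that the following holds. If $g\geq g(n)$ and $\mu$ is admissible, every $\mu$-stationary probability measure on $\chi_n$ is supported on $\chi_n^u$.
\end{thm-M}

The genus has to grow with the rank. For each $g$, the Kodaira--Parshin construction gives semisimple representations $\pi\to\GL_n(\Z)$, for some large $n$, with infinite image and finite mapping class group orbit (see~\cite[\S 10]{LL}). These orbits carry invariant measures, and they avoid $\chi_n^u$.

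The theorem applies to every real or complex reductive subgroup $G\subset\GL_n(\C)$, by pushing measures forward to $\chi_n$. For instance, if $G$ is simple and non-compact, the Zariski dense representations $\pi\to G$ carry no stationary probability measure when $g\geq g(n)$. It also constrains the random orbits of every point.

\begin{cor}\label{cor:orbits}
Let $g\geq g(n)$ and let $\mu$ be admissible. For every $\rho\in\chi_n$, almost every $\omega$, and every compact set $K\subset\chi_n\setminus\chi_n^u$, the set $\{k\,;\,f^k_\omega\cdot\rho\in K\}$ has density zero.
\end{cor}

For points which are typical for the symplectic volume, more is true, in every genus.

\begin{thm}\label{thm:transience}
Let $g\geq2$, $n\geq 2$, and let $\mu$ be admissible. For almost every $\rho\in\chi(\pi;\SL_n(\C))$ with respect to the symplectic volume, and almost every $\omega$, the sequence $f_\omega^k\cdot\rho$ goes to infinity.
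\end{thm}

The Main Theorem reduces the classification of stationary measures to the compact space $\chi_n^u$, which is the setting of the criteria of Brown, Eskin, Filip and Rodriguez Hertz~\cite{BEFR}. We do not prove that stationary measures on $\chi_n^u$ are invariant. Also, our proof gives a very large value for $g(n)$ when $n\geq 3$.

\subsection{Earlier work}
The compactness theorem of~\cite{CDM1} and its analogue for polynomial automorphisms of $\C^2$, due to Nerri\`ere~\cite{Ne}, both concern complex surfaces. On character varieties of higher dimension, the closest results deal with orbits or with invariant measures. Biswas, Gupta, Mj and Whang classified the finite and the bounded orbits for $\SL_2(\C)$ in positive genus~\cite{BGMW}. Landesman and Litt proved that a representation with a finite orbit has finite image if $n<\sqrt{g+1}$~\cite{LL}. Invariant measures are classified in~\cite{BM} for Deroin--Tholozan representations, and in~\cite{CDM2} for free groups of large rank and compact target groups. For the punctured torus, the directions along which orbits escape are studied in~\cite{TWZ,GMB}.

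\subsection{Strategy}
For finitely supported $\mu$, the limit of the random walk in the sphere $\PML$ of projective measured laminations has a singular distribution~\cite{Ga}. Thus, information on Lebesgue almost every direction is of no direct use. We produce instead an {\sl{open}} set of directions along which the orbit escapes. It plays the role of the trapping neighborhoods of~\cite{CDM1}.

We treat separately the semisimple and the central parts of the Zariski closure of $\rho(\pi)$. For the semisimple part, we show that a stationary measure is carried by a finite orbit or by algebraically generic representations (Section~\ref{sec:invariant}), and that a generic representation is bounded or escapes along an open set (Sections~\ref{sec:infinity} and~\ref{sec:generic}). For the central part there is no such open set. There the action is linear, and we use the argument of Bougerol and Picard~\cite{BP}, as in~\cite{CDM1}.

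Several other ideas are borrowed. Section~\ref{sec:simple} is a linear version, for surfaces, of the redundancy arguments of~\cite{DT,CDM2}. The use of twist flows goes back to Goldman and Xia~\cite{GX}; see~\cite{GT} for orbit closures in rank two. Combining the variation of a Hodge structure, or of an energy, with a Riemann--Roch estimate is an idea of~\cite{LL,MT}. Lemma~\ref{lem:pingpong} is a form of the Anosov property along a lamination~\cite{MMMZ}.

\section{Simple loops in large genus}\label{sec:simple}

\subsection{Markings}
Set $[a,b]=aba^{-1}b^{-1}$. A {\bf{marking}} is the image under $\Aut^+(\pi)$ of a standard system of generators $(a_1,b_1,\ldots,a_g,b_g)$, with $\prod_i[a_i,b_i]=1$. The pairs $(a_i,b_i)$ are its {\bf{handles}}, and a {\bf{block}} is a set of consecutive handles. An element of $\pi$ is {\bf{simple}} if it is represented by a {\sl{non-separating}} simple closed curve. The simple elements form the orbit of $a_1$ under $\Aut^+(\pi)$.

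A marking remains a marking after a cyclic permutation of its handles, after the move $(a,b)\mapsto(ab,b)$ on one handle, and after each of the following moves on two consecutive handles:
\begin{align}
(x,y,a,b)&\mapsto(a,\ b,\ c^{-1}xc,\ c^{-1}yc), & c&=[a,b],\label{eq:swap}\\
(a,b,x,y)&\mapsto(a,\ exb,\ exe^{-1},\ yx^{-1}e^{-1}), & e&=ba^{-1}b^{-1}.\label{eq:slide}
\end{align}
Indeed, these moves are invertible and preserve the product of the commutators; the second one is a Dehn twist along $ex$.

An {\bf{ordered product}} is an element $u_1\cdots u_g$ with $u_i\in\{1,a_i,a_ib_i\}$. If some $u_i$ is non-trivial, the product is simple. To see this, use the move $(a,b)\mapsto (ab,b)$ to reduce to $u_i\in\{1,a_i\}$. The product is then a simple loop surrounding some of the holes of $\Sigma$ cut along the $a_i$, and its homology class is not zero.

\subsection{Redundancy}
Given $\rho\colon\pi\to\GL_m(\C)$, let $\mathcal A$ be the linear span of $\rho(\pi)$. The algebra {\bf{generated}} by a block is the unital algebra generated by the images of its elements. Being finite dimensional, it contains their inverses.

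\begin{lem}\label{lem:redundancy}
Let $m,r\geq 1$. If $g$ is large in terms of $(m,r)$, then for every $\rho\colon\pi\to\GL_m(\C)$ there is a marking that starts with $r$ consecutive blocks, each of which generates $\mathcal A$.
\end{lem}

\begin{proof}
Set $R=2^{m^2}r$ and cut a block of length $R^{m^2}$ into $R$ equal blocks. If one of them generates a smaller algebra than the whole, repeat the operation with it. The dimension drops fewer than $m^2$ times. So we find $R$ consecutive blocks that generate the same algebra $\mathcal B$.

Suppose $\mathcal B\neq\mathcal A$. After a cyclic permutation, there is a handle $(x,y)$ to the left of our blocks whose image is not contained in $\mathcal B$, while the handles between it and the blocks are mapped into $\mathcal B$. Replacing $x$ by $xy$ if necessary, we have $\rho(x)\notin\mathcal B$.

Move this handle to the right through all the blocks, by~\eqref{eq:swap}. Each time it has just crossed the last handle $(a,b)$ of an even numbered block, apply~\eqref{eq:slide}. During this process $\rho(x)$ is only conjugated by units of $\mathcal B$. In each even block, one generator has been replaced by an element whose image lies in $\mathcal B^\times\rho(x)\mathcal B^\times$; the odd blocks are unchanged. Merging each odd block with the next one, we get $R/2$ consecutive blocks which all generate the algebra $\mathcal B[\rho(x)]\supsetneq\mathcal B$. After at most $m^2$ such operations, we reach $\mathcal A$.
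\end{proof}

\begin{lem}\label{lem:products}
If $m^2$ consecutive blocks each generate $\mathcal A$, the images of the ordered products supported in these blocks span $\mathcal A$.
\end{lem}

\begin{proof}
Let $U_j$ be the span obtained with the first $j$ blocks, with $U_0=\C$. If $U_{j+1}=U_j$, then $U_j$ is stable under right multiplication by $\rho(a_i)$ and $\rho(a_ib_i)$ for every handle in the block $j+1$. It is then a right ideal of $\mathcal A$ containing $1$. So the $U_j$ increase strictly until they reach $\mathcal A$.
\end{proof}

\begin{pro}\label{pro:span}
If $g$ is large in terms of $m$, then for every $\rho\colon\pi\to\GL_m(\C)$ the images of the simple elements span $\mathcal A$.

Consequently, let $P$ be a regular function on a linear algebraic group $L$, and let $g$ be large in terms of $(L,P)$. If $\sigma\colon\pi\to L$ is a homomorphism and $P\circ\sigma$ vanishes on the simple elements, then $P\circ\sigma=0$.
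\end{pro}

\begin{proof}
Take $r=m^2+1$ in Lemma~\ref{lem:redundancy}. The elements $a_1u$, with $u$ an ordered product in the last $m^2$ blocks, are simple, and their images span $\rho(a_1)\mathcal A=\mathcal A$. The second assertion follows because $P$ is a matrix coefficient of a finite dimensional representation of $L$.
\end{proof}

\section{Invariant compact subsets and invariant subvarieties}\label{sec:invariant}

\subsection{Energy}
Let $\sigma$ be a semisimple representation of the fundamental group of a closed Riemann surface $X$ of genus $\geq2$. By~\cite{Co,Si}, there is a $\sigma$-equivariant harmonic map to the symmetric space of $\GL_m(\C)$, and it determines a polystable Higgs bundle $(\mathcal E,\Phi)$ of degree $0$. Its energy $E(\sigma,X)$ is a constant multiple of $\Vert\Phi\Vert_{L^2}^2$. It is continuous in $(\sigma,X)$ and vanishes if and only if $\sigma$ is bounded.

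\begin{thm}[Toledo~\cite{Tol}, To\v{s}i\'c~\cite{Tos}]\label{thm:toledo}
The function $E(\sigma,\cdot)$ is smooth and plurisubharmonic on Teichm\"uller space. If a Beltrami differential $\kappa$ is in the kernel of its Levi form at $X$, there is a smooth section $\xi$ of $\End(\mathcal E)$ such that $\kappa\Phi=\overline\partial\xi$ and $[\Phi,\xi]=0$.
\end{thm}

The semisimple case follows from the irreducible one, since $E$ is additive under direct sums.

\begin{pro}\label{pro:bounded}
Let $Y$ be a compact surface of genus $p>\max(m^2,2)$ with one boundary component. Let $\tau\colon\pi_1(Y)\to\GL_m(\C)$ be a semisimple representation such that $\tau(\partial Y)$ has finite order. If the $\Mod(Y)$-orbit of the character of $\tau$ is relatively compact, then $\tau$ is bounded.
\end{pro}

\begin{proof}
{\bf{Step 1.--}} The representation $\tau$ factors through the fundamental group $\Lambda$ of a closed orbifold of genus $p$ with one cone point. Let $\Lambda'$ be a torsion free normal subgroup of finite index and set $\Delta=\Lambda/\Lambda'$. Each point $X$ of the Teichm\"uller space $\mathcal T_{p,1}$ determines a Galois cover $X'\to X$ with group $\Delta$, and $X'$ depends holomorphically on $X$. For a semisimple representation $\sigma$ of $\Lambda$, set $E(\sigma,X)=E(\sigma_{|\Lambda'},X')/|\Delta|$. This is the energy of a $\Lambda$-equivariant harmonic map, so it is invariant under the diagonal action of $\Mod(Y)$.

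Let $K$ be the closure of the orbit of $\tau$. The function
\begin{equation}
\overline E(X)=\max_{\sigma\in K}E(\sigma,X)
\end{equation}
is continuous, plurisubharmonic and invariant. It induces a function on the moduli space $\mathcal M_{p,1}$ which is constant on every connected compact analytic subset. The map $\mathcal M_{p,1}\to\mathcal M_p$ is proper with connected fibers, and any two points of $\mathcal M_p$ lie on a complete connected curve because $p\geq3$ (see~\cite[Chapter 2]{HM}). Thus $\overline E$ is constant.

Fix $X$ and choose $\sigma\in K$ with $E(\sigma,X)=\overline E$. By the maximum principle, $E(\sigma,\cdot)$ is constant. It suffices to prove that the $\Delta$-equivariant Higgs bundle $(\mathcal E,\Phi)$ of $\sigma$ on $X'$ has $\Phi=0$, for then $\overline E=0$.

{\bf{Step 2.--}} Assume $\Phi\neq0$. Let $\mathcal Z'\subset\End(\mathcal E)$ be the subbundle defined by the kernel of $\mathrm{ad}(\Phi)$. The Higgs bundle $(\End(\mathcal E),\mathrm{ad}(\Phi))$ is semistable of degree $0$, so every subsheaf of $\mathcal Z'$ has degree $\leq0$. View $\Phi$ as a morphism $T_{X'}\to\mathcal Z'$, and take the $\Delta$-invariant parts of the direct images on $X$. We get a non-zero morphism $T\to\mathcal Z$ from a line bundle to a vector bundle of rank $\leq m^2$. Subsheaves of $\mathcal Z$ have degree $\leq 0$, since their pull-backs embed in $\mathcal Z'$.

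The space $H^1(X,T)=H^1(X',T_{X'})^\Delta$ is the tangent space to $\mathcal T_{p,1}$, along which the energy is constant. As the Levi form is semipositive, this space lies in its kernel. By Theorem~\ref{thm:toledo}, the map $H^1(X,T)\to H^1(X,\mathcal Z)=H^1(X',\mathcal Z')^\Delta$ is zero.

Let $\mathcal L\subset\mathcal Z$ be the saturation of the image of $T$. The map $H^1(T)\to H^1(\mathcal L)$ is onto, so $H^1(\mathcal L)\to H^1(\mathcal Z)$ is zero. The long exact sequence and the Riemann--Roch formula give
\begin{equation}
h^0(\mathcal Z/\mathcal L)\geq h^1(\mathcal L)\geq p-1-\deg\mathcal L.
\end{equation}
Let $\mathcal F\subset\mathcal Z/\mathcal L$ be the subsheaf generated by the global sections. Its preimage in $\mathcal Z$ has degree $\leq0$, so $\deg\mathcal F\leq-\deg\mathcal L$. Moreover $\mathcal F$ contains a trivial subsheaf of the same rank, with a quotient of length $\deg \mathcal F$. Hence
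\begin{equation}
h^0(\mathcal Z/\mathcal L)=h^0(\mathcal F)\leq\deg\mathcal F+\mathrm{rank}\,\mathcal F\leq-\deg\mathcal L+m^2-1.
\end{equation}
We obtain $p\leq m^2$, a contradiction.
\end{proof}

\subsection{Full representations and twists}\label{par:full}
From now on, $\s$ is a non-zero complex semisimple Lie algebra with Killing form $\langle\cdot,\cdot\rangle$, and $G=\Aut(\s)\subset\GL(\s)$. We set $D=\dim G$. Until the end of Section~\ref{sec:generic}, ``$g$ is large'' means large in terms of $\s$.

A representation $\rho\colon\pi\to G$ is {\bf{full}} if the Zariski closure $H$ of its image contains $G^\circ$ and acts irreducibly on $\s$. Such a representation has a closed conjugacy class and a finite centralizer. It is a smooth point of $\Hom(\pi;G)$, with tangent space $Z^1(\pi;\s)$ of dimension $(2g-1)D$. The space $H^1(\pi;\s)$ has dimension $(2g-2)D$ and carries Goldman's symplectic form $\varpi$~\cite{Go1}.

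For a regular semisimple $x\in G^\circ$, let $\pr_x$ be the orthogonal projection of $\s$ onto the Cartan subalgebra $\s^x$. We call $\beta\in\pi$ {\bf{regular}} if it is simple and $\rho(\beta)$ is a regular semisimple element of $G^\circ$. We then set $\mathfrak t_\beta=\s^{\rho(\beta)}$ and
\begin{equation}
r_\beta\colon H^1(\pi;\s)\to\mathfrak t_\beta,\qquad r_\beta(u)=\pr_{\rho(\beta)}(u(\beta)).
\end{equation}
This is the derivative of the conjugacy class of $\rho(\beta)$, read in a maximal torus.

Choose a marking with $a_1=\beta$. For $\xi\in\mathfrak t_\beta$, the {\bf{twist}} deformation replaces $\rho(b_1)$ by $\rho(b_1)\exp(t\xi)$ and fixes the other generators. By~\cite{Go2}, its tangent class $u_{\beta,\xi}$ satisfies
\begin{equation}\label{eq:duality}
\varpi(u_{\beta,\xi},u)=\pm\langle\xi,r_\beta(u)\rangle .
\end{equation}
The $N$-th power of the Dehn twist $T_\beta$ replaces $\rho(b_1)$ by $\rho(b_1)\rho(\beta)^{\pm N}$.

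\begin{lem}\label{lem:pairing}
Let $g$ be large and $\rho$ full. If $u,u'\in H^1(\pi;\s)$ are non-zero, there is a regular $\beta$ with $\langle r_\beta(u),r_\beta(u')\rangle\neq0$.
\end{lem}

\begin{proof}
Write the characteristic polynomial of $x\in G^\circ$ on $\s$ as $(t-1)^\ell\psi_x(t)$, where $\ell$ is the rank of $\s$. Then $\psi_x(1)\neq0$ if and only if $x$ is regular semisimple, and in that case $\psi_x(x)=\psi_x(1)\pr_x$. Define a regular function $P$ on $L=(\s\oplus\s)\rtimes G$ by
\begin{equation}
P(v,v',x)=\psi_x(1)\,\langle\psi_x(x)v,v'\rangle
\end{equation}
for $x\in G^\circ$, and by $P=0$ on the other components.

Choosing cocycles, we get a homomorphism $\sigma=(u,u',\rho)\colon\pi\to L$. If the lemma fails, $P\circ\sigma$ vanishes on the simple elements. By Proposition~\ref{pro:span}, $P$ vanishes on the Zariski closure $L_\sigma$ of $\sigma(\pi)$.

The group $L_\sigma$ maps onto $H$, and the kernel is an $H$-submodule $M\subset\s\oplus\s$. Both projections of $M$ are non-zero. Otherwise $u$ or $u'$ would come from an algebraic cocycle of the reductive group $H$, and would be a coboundary. Since $\s$ is irreducible, $M$ contains $\{(v,cv)\,;\,v\in\s\}$ for some $c\neq0$.

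Fix a regular semisimple $x\in G^\circ$. The quadratic form $\langle\pr_xv,v'\rangle$ vanishes on a translate of $M$, hence on $M$. Thus $\langle\pr_xv,v\rangle=0$ for all $v\in\s$, which is false.
\end{proof}

\subsection{Subvarieties of positive measure}

\begin{pro}\label{pro:subvarieties}
Let $g$ be large and $\mu$ admissible. Let $\nu$ be an ergodic $\mu$-stationary probability measure on $\chi(\pi;G)$, carried by full representations. Then either $\nu$ is supported on a finite orbit, or $\nu$ vanishes on every subvariety of dimension $<(2g-2)D$.
\end{pro}

\begin{proof}
Let $d$ be the smallest dimension of an irreducible subvariety of positive measure. Distinct irreducible subvarieties of dimension $d$ meet in null sets, so finitely many of them have maximal measure. By stationarity they are permuted by $\Gamma$, and by ergodicity their union $Z$ has full measure. We must show that $d=0$ or $d=(2g-2)D$.

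Let $\widetilde Z\subset\Hom(\pi;G)$ be the preimage of $Z$. Near a full representation, the fibers of the quotient map are conjugacy classes, and $\widetilde Z$ has dimension $d+D$. Subvarieties of dimension $<d$ are null, so we can choose a full $\rho\in\widetilde Z$ with the following two properties.
\begin{itemize}
\item It is a smooth point of $\widetilde Z$.
\item For every $\beta\in\pi$ and every algebraic representation of $G$, the multiplicity of the eigenvalue $1$ of $\rho'(\beta)$ is constant for $\rho'\in\widetilde Z$ near $\rho$.
\end{itemize}
Indeed, this excludes countably many nowhere dense, conjugation invariant, algebraic subsets of $\widetilde Z$. Let $W\subset H^1(\pi;\s)$ be the image of $T_\rho\widetilde Z$. It has dimension $d$.

Let $\beta$ be regular and let $\mathfrak a_\beta\subset\mathfrak t_\beta$ be the Lie algebra of the Zariski closure of $\langle\rho(\beta)\rangle$. It is the intersection of the kernels of the differentials of those characters of the maximal torus which are trivial on $\rho(\beta)$. Every such character is a weight of some representation of $G$. By the second property, it remains trivial on $\rho'(\beta)$, conjugated into the torus, for $\rho'\in\widetilde Z$ near $\rho$. Hence $r_\beta(W)\subset\mathfrak a_\beta$.

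On the other hand, $\widetilde Z$ is Zariski closed and invariant under a power of $T_\beta$. So $u_{\beta,\xi}\in W$ for all $\xi\in\mathfrak a_\beta$. If $W^\perp$ denotes the $\varpi$-orthogonal of $W$, Equation~\eqref{eq:duality} shows that $r_\beta(W^\perp)$ is orthogonal to $\mathfrak a_\beta$.

Thus $\langle r_\beta(u),r_\beta(u')\rangle=0$ for all $u\in W$, $u'\in W^\perp$ and all regular $\beta$. By Lemma~\ref{lem:pairing}, $W=0$ or $W^\perp=0$.
\end{proof}

\section{Dynamics at infinity}\label{sec:infinity}

In this section, $g\geq 2$ is arbitrary. We write $\sr$ for the spectral radius and $i(\cdot,\cdot)$ for the geometric intersection number. A linear representation $\rho$ of $\pi$ is {\bf{escaping}} if there are a non-empty open set $\mathcal U\subset\PML$, a non-empty multicurve $\gamma$, and $c>0$ such that
\begin{equation}
\sr(\rho(\alpha))\geq e^{c\,i(\alpha,\gamma)}
\end{equation}
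for every simple closed curve $\alpha\in\mathcal U$. This property is invariant under $\Aut^+(\pi)$.

\subsection{From random paths to laminations}

\begin{pro}\label{pro:escape}
Let $\mu$ be admissible. If $\rho$ is escaping, $f^k_\omega\cdot\rho$ goes to infinity in the character variety with positive probability. In particular, almost no point of a $\mu$-stationary probability measure is escaping.
\end{pro}

\begin{proof}
Fix a simple closed curve $\alpha$. Set $w_k=f_0^{-1}\cdots f_{k-1}^{-1}$ and $\alpha_k=w_k(\alpha)$, so that $(f^k_\omega\cdot\rho)(\alpha)=\rho(\alpha_k)$.

Kaimanovich and Masur proved that, for any random walk generating a non-elementary subgroup and any point $X$ of Teichm\"uller space, $w_kX$ converges almost surely in Thurston's compactification to a filling, uniquely ergodic lamination $\lambda(\omega)$~\cite[Theorem 2.2.4]{KM}. The law of $\lambda(\omega)$ is stationary, so its support is $\Gamma$-invariant. Finite index subgroups act minimally on $\PML$; hence this law has full support.

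The length of $\alpha_k$ on $w_kX$ does not depend on $k$. So every limit of $(\alpha_k)$ in $\PML$ has zero intersection with $\lambda(\omega)$, and is equal to $\lambda(\omega)$. As $\lambda(\omega)$ is filling, $i(\alpha_k,\gamma)\to\infty$. With positive probability $\lambda(\omega)\in\mathcal U$, and then $\sr(\rho(\alpha_k))\to\infty$.

The last assertion follows from the Poincar\'e recurrence theorem, applied to the skew product on $\Omega\times\chi$, which preserves $\mu^\N\otimes\nu$.
\end{proof}

\subsection{Trapping regions}
A linear map is {\bf{proximal}} if it has a unique eigenvalue of maximal modulus, and this eigenvalue is simple. It is {\bf{biproximal}} if its inverse is proximal too.

Let $\rho\colon\pi\to\GL(V)$ satisfy $|\det\rho|=1$ and $\dim V\geq2$. Let $\gamma$ be an oriented multicurve whose components have biproximal holonomy. Along each component, the flat bundle of $\rho$ carries two parallel projectors of rank one, $\Pi^+$ and $\Pi^-$, associated with the largest and the smallest eigenvalue. An arc with endpoints on $\gamma$, with parallel transport $h$, is {\bf{transverse}} if
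\begin{equation}
\Pi^\epsilon h^{\pm1}\Pi^{\epsilon'}\neq0\qquad\text{for all choices of signs.}
\end{equation}
This does not change when the endpoints slide along $\gamma$.

\begin{lem}\label{lem:pingpong}
Suppose there is a multicurve $\lambda$, in minimal position with $\gamma$, such that the components of $\lambda\setminus\gamma$ are transverse arcs whose isotopy classes cut $\Sigma\setminus\gamma$ into hexagons. Then $\rho$ is escaping.
\end{lem}

\begin{proof}
{\bf{Step 1.--}} Fix a hyperbolic metric, make all curves geodesic, and choose one segment of $\lambda\setminus\gamma$ in each isotopy class. There is a neighborhood $\mathcal U_0$ of $\lambda$ in $\PML$ such that every simple closed geodesic $\alpha\in\mathcal U_0$ contains a segment close to each of the chosen ones. These segments of $\alpha$ cut $\Sigma\setminus\gamma$ into geodesic hexagons of bounded perimeter. Any other component of $\alpha\setminus\gamma$ lies in one of the hexagons. So it has bounded length, and it is isotopic to one of the chosen segments.

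Choose a base point on each component of $\gamma$, and join the endpoints of the components of $\alpha\setminus\gamma$ to the base points along $\gamma$. We obtain $k=i(\alpha,\gamma)$ transverse arcs, whose parallel transports $h_1,\ldots,h_k$ belong to a finite set independent of $\alpha\in\mathcal U_0$.

{\bf{Step 2.--}} Let $T$ be the product of the Dehn twists along the components of $\gamma$. The holonomy of $T^N(\alpha)$ is conjugate to $A_1\cdots A_k$, with $A_j=x_j^{\epsilon_jN}h_j$, where $x_j$ is the holonomy of a component of $\gamma$ and $\epsilon_j=\pm1$. Since $|\det|=1$, the top eigenvalue $z_j$ of $x_j^{\epsilon_j}$ satisfies $|z_j|>1$. As $N\to\infty$,
\begin{equation}
A_j=z_j^N(M_j+o(1)),\qquad M_j=\Pi^{\epsilon_j}h_j.
\end{equation}
The rank one maps $M_j$ belong to a finite set, and $M_jM_{j+1}\neq0$ by transversality (indices are taken modulo $k$).

Let $C_j$ be a small closed cone around the image of $M_j$, so small that $M_j$ does not vanish on $C_{j+1}\setminus\{0\}$. For $N$ large, independently of $\alpha$, the map $A_j$ sends $C_{j+1}$ into $C_j$ and multiplies the norms of its vectors by at least $2$. Therefore $\sr(A_1\cdots A_k)\geq2^k$. Since $i(T^N(\alpha),\gamma)=k$, the open set $\mathcal U=T^N(\mathcal U_0)$ is as required.
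\end{proof}

\begin{cor}\label{cor:rank2}
Every unbounded Zariski dense representation $\pi\to\PGL_2(\C)=\Aut(\mathfrak{sl}_2)$ is escaping.
\end{cor}

\begin{proof}
Such a representation is non-elementary. By a theorem of Gallo, Kapovich and Marden~\cite[Part A]{GKM}, there is a pants decomposition $\gamma$ such that the group of each pair of pants is mapped isomorphically onto a Schottky group. The components of $\gamma$ are loxodromic, hence biproximal on $\mathfrak{sl}_2$. Let $\lambda$ be a multicurve that meets each pair of pants along its three seams. Each seam is transverse, because non-commuting elements of a Schottky group have no common fixed point on the Riemann sphere. Lemma~\ref{lem:pingpong} applies.
\end{proof}

\section{Generic representations}\label{sec:generic}

We fix a $\Qbar$-structure on $\s$. A full representation $\rho\colon\pi\to G$ is {\bf{generic}} if its matrix coefficients generate a field of transcendence degree $(2g-1)D$ over $\Qbar$. This property is invariant under $\Aut^+(\pi)$. The goal of this section is the following alternative.

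\begin{thm}\label{thm:alternative}
If $g$ is large, every generic representation $\pi\to G$ is bounded or escaping.
\end{thm}

An element of $G$ is {\bf{elliptic}} if its eigenvalues have modulus $1$. Following~\cite{Ma}, we call $\rho$ {\bf{totally elliptic}} if it maps every simple element to an elliptic one. The theorem is the conjunction of Propositions~\ref{pro:nonelliptic} and~\ref{pro:elliptic} below.

Let $V_0$ be the tensor product of the simple ideals of $\s$. The group $G$ acts on $V_0$ with finite kernel and with $|\det|=1$. The action of $G^\circ$ is irreducible, so each component of $G$ spans $\End(V_0)$.

\subsection{Independence}
Let $F\subsetneq\Sigma$ be a compact connected subsurface. By the exact sequence of the pair $(\Sigma,F)$ and Lefschetz duality,
\begin{equation}\label{eq:coker}
\mathrm{coker}\big(Z^1(\pi;\s)\to Z^1(\pi_1(F);\s)\big)\hookrightarrow H^2(\Sigma,F;\s)\simeq H_0(\Sigma\setminus F;\s).
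\end{equation}
The last space vanishes if no component of $\Sigma\setminus F$ has a non-zero invariant vector in $\s$.

\begin{lem}\label{lem:independence}
Let $\rho$ be generic. Suppose that $\Sigma\setminus F$ is connected and has genus $\geq D$. If $(x_1,\ldots,x_k)$ is a free basis of $\pi_1(F)$, then $(\rho(x_1),\ldots,\rho(x_k))$ has transcendence degree $kD$.
\end{lem}

\begin{proof}
The smallest $\Qbar$-subvariety containing $\rho$ is a component of $\Hom(\pi;G)$, and it is smooth at $\rho$. So, for any subsurface, the transcendence degree of the restriction of $\rho$ is at least the rank of the restriction map on cocycles.

Let $Y$ be a subsurface of genus $D$ with one boundary component. By~\eqref{eq:coker}, $\rho_{|\pi_1(Y)}$ has transcendence degree $\geq(2D-1)D$. The tuples in $G^{2D}$ that fix a common non-zero vector of $\s$ form a $\Qbar$-subvariety of dimension $\leq(2D+1)(D-1)$, which is smaller. Hence $\pi_1(Y)$ has no invariant vector. As $\Sigma\setminus F$ contains such a $Y$, the cokernel in~\eqref{eq:coker} is zero.
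\end{proof}

In this situation, $(\rho(x_2),\ldots,\rho(x_k))$ avoids every proper subvariety of its component of $G^{k-1}$ which is defined over the algebraic closure of $\Q(\rho(x_1))$. The spectral projectors of $\rho(x_1)$ are defined over that field. Moreover, $\rho(x_1)$ is semisimple, because the semisimple elements contain a dense open subset of each component of $G$.

We shall also use the following remark. If $x$ is semisimple, there is a sequence $N\to\infty$ of multiples of $|G/G^\circ|$ along which $(z/|z|)^N\to1$ for every eigenvalue $z$ of $x$. Along it, in any representation of a reductive subgroup containing $x$, the matrices $x^{\pm N}/\sr(x^{\pm1})^N$ converge to spectral projectors of $x$.

\subsection{One non-elliptic curve}

\begin{pro}\label{pro:nonelliptic}
Let $g$ be large. A generic representation which is not totally elliptic is escaping.
\end{pro}

\begin{proof}
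Let $q\colon\pi\to Q=H/G^\circ$ be the epimorphism induced by $\rho$. We are free to precompose $\rho$ with automorphisms that preserve $q$.

\smallskip
{\bf{Step 1.--}} {\sl{Given a simple element $\gamma$, we may assume that $\rho(\gamma)$ is not elliptic.}}

Let $\rho(\gamma_0)$ be non-elliptic and let $\gamma_1$ meet $\gamma_0$ once. They form a basis of the fundamental group of a one-holed torus. Let $\Pi$ be the projector of $V_0$ associated with the eigenvalues of $\rho(\gamma_0)$ of maximal modulus; this modulus is $>1$. By Lemma~\ref{lem:independence}, $\tr(\rho(\gamma_1)\Pi)\neq0$. So the trace of $\rho(\gamma_1\gamma_0^N)$ on $V_0$ is unbounded along multiples $N$ of $|Q|$. After precomposition with a suitable power of $T_{\gamma_0}$, which preserves $q$, the element $\rho(\gamma_1)$ is not elliptic. Any two non-separating curves are joined by a chain in which consecutive curves meet once~\cite[Chapter 4]{FM}, and the claim follows.

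\smallskip
{\bf{Step 2.--}} {\sl{A pair of curves.}}

Set $k=2|Q|$ and enumerate $Q\times\{\pm1\}$ as $(q_j,\epsilon_j)_{1\leq j\leq k}$, with $q_1=1$. Set $q_{k+1}=1$. Let $F$ be an oriented thickening of two circles $\gamma$ and $\alpha$ that cross at $k$ points, with signs $\epsilon_1,\ldots,\epsilon_k$ in this order along $\alpha$. The group $\pi_1(F)$ has a free basis $(\gamma,h_1,\ldots,h_k)$ in which
\begin{equation}\label{eq:twisted}
T_\gamma^N(\alpha)=\gamma^{\epsilon_1N}h_1\cdots\gamma^{\epsilon_kN}h_k
\end{equation}
up to conjugacy. Define $q_F\colon\pi_1(F)\to Q$ by $q_F(\gamma)=1$ and $q_F(h_j)=q_j^{-1}q_{j+1}$.

We claim that $F$ embeds in $\Sigma$, with a connected complement of genus $\geq D$, in such a way that $q$ restricts to $q_F$ up to an automorphism of $Q$. We use the theorem of Livingston and Dunfield--Thurston (\cite{Li}, \cite[Theorem 6.20]{DT}): in genus large in terms of $Q$, the image of the fundamental class induces a bijection from the set of epimorphisms onto $Q$, modulo $\Aut^+(\pi)\times\Aut(Q)$, to $H_2(Q;\Z)/\Aut(Q)$.

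The homomorphism $q_F$ extends to the closed surface $\partial(F\times[0,1])$, of genus $k+1$. Its class in $H_2(Q;\Z)$ is zero, since it extends to the handlebody $F\times[0,1]$. Take a connected sum, away from $F\times\{1\}$, with a surface of genus $g-k-1$ carrying an epimorphism with the same class as $q$. The result is equivalent to $q$, which proves the claim.

We relabel the $q_j$ by the automorphism of $Q$. Both $\gamma$ and $\alpha$ are non-separating in $\Sigma$. By Step 1, we may assume that $x=\rho(\gamma)\in G^\circ$ is not elliptic.

\smallskip
{\bf{Step 3.--}} {\sl{A biproximal curve.}}

Fix a system of simple roots of $\s$. For $y\in G^\circ$, let $\theta(y)$ be the set of simple roots which are positive on the Jordan projection of $y$. Recall that $y$ is proximal in an irreducible $G^\circ$-module if and only if $\theta(y)$ contains all the simple roots which are not orthogonal to the highest weight. The group $Q$ permutes the simple roots and commutes with the opposition involution $\iota$. We have $\theta(y^{-1})=\iota\theta(y)$, and $\theta(sys^{-1})=\bar s\,\theta(y)$ if $s\in H$ has image $\bar s\in Q$.

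Choose $s_j\in H(\Qbar)$ above $q_j$, with $s_1=s_{k+1}=1$. Set $x_j=s_jx^{\epsilon_j}s_j^{-1}$ and $y_j=s_j\rho(h_j)s_{j+1}^{-1}$; these elements are in $G^\circ$. By~\eqref{eq:twisted},
\begin{equation}
\rho(T_\gamma^N(\alpha))=x_1^Ny_1\cdots x_k^Ny_k.
\end{equation}
The set $\Theta=\bigcup_j\theta(x_j)$ is non-empty and invariant under $Q$ and $\iota$.

For $\delta\in\Theta$, let $V_\delta$ be an irreducible $G^\circ$-module whose highest weight is a positive multiple of the fundamental weight of $\delta$. Along a sequence of integers $N$ that does not depend on $\delta$, the above product, suitably normalized, converges in $\End(V_\delta)$ to
\begin{equation}
M=\Pi_1y_1\cdots\Pi_ky_k,
\end{equation}
where $\Pi_j$ is a non-zero spectral projector of $x_j$. One of the $\Pi_j$ has rank one, because $\delta\in\theta(x_j)$ for some $j$. The function $\tr(\Pi_1y_1\cdots\Pi_ky_k)$ is multilinear and non-zero on $\End(V_\delta)^k$, so it is non-zero on $(G^\circ)^k$. By Lemma~\ref{lem:independence}, $\tr(M)\neq0$. Thus $M$ is proximal, and proximality is an open condition.

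So, for a suitable $N$, the non-separating curve $\beta=T_\gamma^N(\alpha)$ satisfies $\rho(\beta)\in G^\circ$ and $\theta(\rho(\beta))\supset\Theta$.

Let $\mathfrak u$ be the sum of the positive root spaces whose roots involve an element of $\Theta$, and set $u=\dim\mathfrak u$. Let $V\subset\wedge^u\s$ be the $G^\circ$-module generated by the line $\wedge^u\mathfrak u$. It is irreducible, and the simple roots which are not orthogonal to its highest weight are those of $\Theta$. It is $H$-invariant because $\Theta$ is $Q$-invariant. Since $\iota\Theta=\Theta$, the element $\rho(\beta)$ is biproximal on $V$.

\smallskip
{\bf{Step 4.--}} {\sl{Transverse arcs.}}

Gluing the opposite sides of a $(4g-2)$-gon gives a closed surface of genus $g-1$ with two vertices; the corners of the polygon are alternately of the first and of the second type. Triangulate the polygon by diagonals, including a loop at each of the two vertices. Every edge of this triangulation is non-separating: the two pieces cut by a diagonal are glued along some pair of opposite sides.

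Remove a small disk around each vertex and identify the result with $\Sigma\setminus\beta$. The edges become non-separating arcs that cut $\Sigma\setminus\beta$ into hexagons. Thanks to the two loops, we can give them positive integer weights with the same total on the two sides of $\beta$. Gluing the endpoints of the corresponding parallel copies, we get a multicurve $\lambda$ in minimal position with $\beta$.

Let $h\in\pi$ be obtained by closing one of these arcs along $\beta$. A regular neighborhood of the union of $\beta$ and the arc has a connected complement, and its fundamental group is free on $(\beta,h)$. Since $V$ is $G^\circ$-irreducible, none of the maps $y\mapsto\Pi^\epsilon y^{\pm1}\Pi^{\epsilon'}$ vanishes identically on a component of $H$. By Lemma~\ref{lem:independence}, the arc is transverse.

By Lemma~\ref{lem:pingpong}, the representation of $\pi$ on $V$ is escaping. The spectral radius on $V$ is at most the $u$-th power of the spectral radius on $\s$, so $\rho$ is escaping.
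\end{proof}

\subsection{Totally elliptic representations}

\begin{pro}\label{pro:elliptic}
Let $g$ be large. A generic, totally elliptic representation is bounded.
\end{pro}

\begin{proof}
Let $\mathcal K\subset\Hom(\pi;H)$ be the set of totally elliptic representations. It is closed and invariant under $\Aut^+(\pi)$. Set $m=\dim V_0$.

\smallskip
{\bf{Step 1.--}} {\sl{A real form.}}

The representation $V_0$ of $\pi$ and its conjugate dual have the same traces on simple elements, because these are elliptic. By Proposition~\ref{pro:span}, they have the same character. Being irreducible, they are isomorphic. So $\rho(\pi)$ preserves a non-degenerate Hermitian form $b$ on $V_0$. We shall prove that $b$ is definite.

Let $H_\R$ be the stabilizer of $b$ in $H$, and let $\s_\R$ be its Lie algebra. The real algebraic group $H_\R$ contains $\rho(\pi)$, so it is infinite and $\s_\R\neq0$. The subspace $\s_\R+i\s_\R$ is invariant, hence equal to $\s$. Also $\s_\R\cap i\s_\R=0$, since $\s_\R$ preserves $b$. Thus $\s_\R$ is a real form of $\s$. Near $\rho$, the set $\Hom(\pi;H_\R)$ is a real analytic manifold with tangent space $Z^1(\pi;\s_\R)$.

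\smallskip
{\bf{Step 2.--}} {\sl{The set $\mathcal K$ contains a neighborhood of $\rho$ in $\Hom(\pi;H_\R)$.}}

Let $\beta$ be regular. By Lemma~\ref{lem:independence}, $\rho(\beta)$ generates a Zariski dense subgroup of its maximal torus. As it is elliptic, it generates a dense subgroup of the maximal compact subgroup of this torus. That compact torus lies in $H_\R$, and its Lie algebra is $\mathfrak t_\beta\cap\s_\R$.

By Equation~\eqref{eq:duality} and Lemma~\ref{lem:pairing}, the classes $u_{\beta,\xi}$ span $H^1(\pi;\s)$. We can therefore choose regular elements $\beta_j$ and vectors $\xi_j\in\mathfrak t_{\beta_j}\cap\s_\R$, for $1\leq j\leq d$, such that the $u_{\beta_j,\xi_j}$ form a basis of $H^1(\pi;\s_\R)$.

For $\tau\in\Hom(\pi;H_\R)$ near $\rho$, the element $\tau(\beta_j)$ is regular semisimple and lies in a compact maximal torus of $H_\R$. Let $\phi_j^t(\tau)$ be the twist of $\tau$ along $\beta_j$ in the direction $\pr_{\tau(\beta_j)}(\xi_j)$. If $\tau\in\mathcal K$ and $\tau(\beta_j)$ generates a dense subgroup of its compact torus, then $\phi_j^t(\tau)$ is a limit of images of $\tau$ under powers of $T_{\beta_j}$; hence it belongs to $\mathcal K$.

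Consider the points $\phi_d^{t_d}\circ\cdots\circ\phi_1^{t_1}(\rho)$, for $t=(t_j)$ small. Together with their conjugates, they fill a neighborhood of $\rho$. The density condition holds at each of the $d$ intermediate points, unless $t$ satisfies one of countably many analytic equations, and none of these equations holds at $t=0$. So these points lie in $\mathcal K$ for a dense set of parameters, hence for all.

\smallskip
{\bf{Step 3.--}} {\sl{Bounded orbits on a subsurface.}}

By Lemmas~\ref{lem:redundancy} and~\ref{lem:products}, there are a marking and an integer $p>\max(m^2,2)$ such that
\begin{itemize}
\item[(a)] the first $p$ handles generate $\End(V_0)$;
\item[(b)] the ordered products in the other handles span $\End(V_0)$.
\end{itemize}
Both conditions hold for every $\tau$ near $\rho$. Let $Y$ be the subsurface carrying the first $p$ handles, and set $c=\prod_{i\leq p}[a_i,b_i]$.

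Let $\tau\in\mathcal K$ satisfy (b). Each $\varphi\in\Mod(Y)$ transforms the marking into a marking with the same last $g-p$ handles. So, if $s=\varphi(a_i)$ or $s=\varphi(a_ib_i)$ with $i\leq p$, and if $u$ is an ordered product in the last handles, then $su$ is simple. Hence
\begin{equation}
|\tr(\tau(s)\tau(u))|\leq m.
\end{equation}
By (b), the matrices $\tau(s)$ are bounded independently of $\varphi$, and so are their inverses. Thus {\sl{the $\Mod(Y)$-orbit of $\tau_{|\pi_1(Y)}$ is bounded in $\Hom(\pi_1(Y);\GL(V_0))$}}.

\smallskip
{\bf{Step 4.--}} {\sl{Conclusion.}}

Apply Step 3 to $\rho$ and to the powers of the twist along $\partial Y$, which acts on $\pi_1(Y)$ by conjugation by $c$. By (a), the conjugations by $\rho(c)^N$, $N\in\Z$, are uniformly bounded on $\End(V_0)$. So $\rho(c)$ generates a relatively compact subgroup of $H_\R$, and it is a limit of elements of finite order of $H_\R$.

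By (a) and (b), neither $Y$ nor its complement has an invariant vector in $\s$. Applying~\eqref{eq:coker} to an annulus around $\partial Y$, we see that $\tau\mapsto\tau(c)$ is a submersion $\Hom(\pi;H_\R)\to H_\R$ at $\rho$. By Step 2, there is $\tau\in\mathcal K\cap\Hom(\pi;H_\R)$ satisfying (a) and (b), and such that $\tau(c)$ has finite order.

By Step 3 and Proposition~\ref{pro:bounded}, $\tau(\pi_1(Y))$ preserves a positive definite Hermitian form on $V_0$. This group is irreducible and also preserves $b$. By Schur's lemma $b$ is definite. So $H_\R$ is compact and $\rho$ is bounded.
\end{proof}

\section{Stationary measures}

We fix an admissible measure $\mu$ and prove the Main Theorem.

\subsection{The semisimple part}

\begin{pro}\label{pro:semisimple}
Suppose that $g$ is large in terms of $\s$, or that $\s=\mathfrak{sl}_2$ and $g\geq2$. If a $\mu$-stationary probability measure $\nu$ on $\chi(\pi;\Aut(\s))$ is carried by full representations, then $\nu$-almost every representation is bounded.
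\end{pro}

\begin{proof}
For $\mathfrak{sl}_2$, combine Corollary~\ref{cor:rank2} and Proposition~\ref{pro:escape}. In general, we may assume that $\nu$ is ergodic and apply Proposition~\ref{pro:subvarieties}.

If $\nu$ is supported on a finite orbit, we apply Proposition~\ref{pro:bounded} to the representation on $\s$, with $Y$ the complement of a disk in $\Sigma$.

Otherwise, almost every character avoids all the $\Qbar$-subvarieties of dimension $<(2g-2)D$, because there are countably many of them. It is then the character of a generic representation. By Theorem~\ref{thm:alternative} this representation is bounded or escaping, and Proposition~\ref{pro:escape} excludes the second case almost surely.
\end{proof}

\subsection{The central part}
For each homomorphism $q\colon\pi\to\Sym(n)$, let $\Sigma_q$ be the cover of $\Sigma$ associated with $\ker q$. The group $\Aut^+(\pi)$ acts linearly on the finite direct sum
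\begin{equation}
\mathcal W=\bigoplus_qH^1(\Sigma_q;\R)=\bigoplus_q\Hom(\ker q;\R)
\end{equation}
and preserves the intersection form $\varpi$. Let $\widetilde\Gamma\subset\Aut^+(\pi)$ be the preimage of $\Gamma$. Let $\widetilde\mu$ be a lift of $\mu$ that charges every lift of every element of the support. The support of $\widetilde\mu$ generates $\widetilde\Gamma$ as a semigroup.

\begin{lem}\label{lem:linear}
Suppose that $g$ is large in terms of $n$, or that $n\leq2$. The only $\widetilde\mu$-stationary probability measure on $\mathcal W$ is the Dirac mass at $0$.
\end{lem}

\begin{proof}
{\bf{Step 1.--}} {\sl{A class $v\in H^1(\Sigma_q;\R)$ that vanishes on every component of the preimage of every non-separating simple closed curve is zero.}}

Extend $v\colon\ker q\to\R$ by $0$ to a function on $\pi$. This function is a matrix coefficient of the representation induced from $w\mapsto\left(\begin{smallmatrix}1&v(w)\\0&1\end{smallmatrix}\right)$, whose dimension is at most $2\cdot n!$. It vanishes on the simple elements, so it is zero by Proposition~\ref{pro:span} if $g$ is large.

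If $n\leq2$, then $\ker q$ is generated by powers of simple elements, for every $g$. This is clear if $q$ is trivial. Otherwise, there is a marking in which $b_1$ is the only generator with a non-trivial image. Then $\ker q$ is generated by $b_1^2$, the other generators, and their conjugates by $b_1$.

\smallskip
{\bf{Step 2.--}} Each non-separating curve $s$ provides an element of $\widetilde\Gamma$, a power of $T_s$, which fixes every $q$ and lifts to every $\Sigma_q$ as a product of positive powers of the twists along the components $s_j$ of the preimage of $s$. It acts on $\mathcal W$ as $1+\mathcal N_s$, with $\mathcal N_s^2=0$ and
\begin{equation}
\varpi(\mathcal N_sv,v)=\pm\sum_jc_j\,v(s_j)^2,\qquad c_j>0.
\end{equation}
Let $W\subset\mathcal W$ be a $\widetilde\Gamma$-invariant subspace and set $W_0=\sum_s\mathcal N_s(W)\subset W$. If $v\in W$ is $\varpi$-orthogonal to $W_0$, then all the $v(s_j)$ vanish, so $v=0$ by Step 1. Thus $W$ embeds in the dual of $W_0$, and $W_0=W$.

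\smallskip
{\bf{Step 3.--}} Let $\eta$ be stationary and let $W$ be the span of its support. By a lemma of Furstenberg and Guivarc'h--Raugi~\cite[Lemma II.2.1]{BL}, for almost every sequence $\omega=(f_i)$ there is a probability measure $\eta_\omega$ such that
\begin{equation}
(f_0\cdots f_kf)_*\eta\to\eta_\omega\qquad\text{for every }f\in\widetilde\Gamma,
\end{equation}
and $\eta$ is the average of the $\eta_\omega$.

The restrictions $A_k$ of $f_0\cdots f_k$ to $W$ are bounded. Otherwise, along a subsequence, $A_kv\to\infty$ for all $v$ outside a proper subspace of $W$, and $(A_k)_*\eta$ would lose mass at infinity.

Let $A$ be a limit of $(A_k)$. Taking $f=(1+\mathcal N_s)^N$, we see that the law of $Av+N\,A\mathcal N_sv$ under $\eta$ is $\eta_\omega$ for every $N$. This forces $A\mathcal N_sv=0$ almost surely, hence $A\mathcal N_s=0$ on $W$. By Step 2, $A=0$. So $\eta_\omega=\delta_0$ almost surely, and $\eta=\delta_0$.
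\end{proof}

\subsection{Proof of the Main Theorem}
Only finitely many semisimple Lie algebras embed in $\mathfrak{gl}_n$. Choose $g(n)$ so that Proposition~\ref{pro:semisimple} applies to each of them and Lemma~\ref{lem:linear} applies to $n$. For $n\leq2$, we can take $g(n)=2$.

Let $\nu$ be a $\mu$-stationary probability measure on $\chi_n$. For a semisimple $\rho$, let $H_\rho$ be the Zariski closure of its image. It is reductive. Let $\s_\rho$ be the derived algebra of its Lie algebra, and let $Z_\rho$ be the connected center of $H_\rho^\circ$. There are countably many conjugacy classes of reductive subgroups of $\GL_n(\C)$, and they partition $\chi_n$ into Borel sets on which the following constructions are measurable.

The algebra $\s_\rho$ is the direct sum of its minimal $\rho$-invariant ideals. Each ideal isomorphic to a given $\s$ defines a full representation $\pi\to\Aut(\s)$, up to conjugacy. Summing the corresponding Dirac masses and integrating with respect to $\nu$, we get a finite $\mu$-stationary measure on $\chi(\pi;\Aut(\s))$. By Proposition~\ref{pro:semisimple},
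\begin{itemize}
\item[(1)] for $\nu$-almost every $\rho$, the action of $\pi$ on $\s_\rho$ is bounded.
\end{itemize}

The weight spaces of the torus $Z_\rho$ in $\C^n$ are permuted by $\pi$. Add zero spaces, fixed by $\pi$, to get a list of $n$ spaces. Each of the $n!$ numberings $(E_1,\ldots,E_n)$ of this list gives a homomorphism $q\colon\pi\to\Sym(n)$ and $n$ vectors
\begin{equation}
v_i=\log|\det\rho_{|E_i}|\in\Hom(\ker q;\R)\subset\mathcal W.
\end{equation}
The sum of the Dirac masses at these $n\cdot n!$ vectors depends only on the conjugacy class of $\rho$, and it is equivariant under $\Aut^+(\pi)$. Its integral with respect to $\nu$ is a finite $\widetilde\mu$-stationary measure on $\mathcal W$. By Lemma~\ref{lem:linear},
\begin{itemize}
\item[(2)] for $\nu$-almost every $\rho$, all the $v_i$ vanish.
\end{itemize}

The homomorphism $H_\rho^\circ\to\Aut(\s_\rho)\times(\C^\times)^n$ given by the adjoint action and by the determinants on the $E_i$ has a finite kernel. It is therefore proper. By (1) and (2), the finite index subgroup $\rho(\pi)\cap H_\rho^\circ$ is relatively compact. So $\rho\in\chi_n^u$ for $\nu$-almost every $\rho$. Since $\chi_n^u$ is closed, the Main Theorem is proved. \qed

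\section{Application: random orbits}

\subsection{Proof of Corollary~\ref{cor:orbits}}
Extend the action to the one point compactification of $\chi_n$. By Breiman's law of large numbers (see~\cite{BQ}), for almost every $\omega$, every limit of the measures $\frac1N\sum_{k=1}^N\delta_{f_\omega^k\cdot\rho}$ is stationary. By the Main Theorem, such a limit is carried by $\chi_n^u\cup\{\infty\}$. It gives no mass to the closed set $K$, which proves the corollary. \qed

\subsection{Proof of Theorem~\ref{thm:transience}}
The variety $\chi=\chi(\pi;\SL_n(\C))$ is irreducible and has symplectic singularities~\cite{BS}. So its symplectic form extends to a resolution, and the invariant symplectic volume is finite on compact sets.

\smallskip
{\bf{Step 1.--}} {\sl{Almost every $\rho$ is escaping.}}

Fix a pants decomposition $\gamma$ and a multicurve $\lambda$ made of its seams. Consider the following two conditions.
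\begin{itemize}
\item For each component of $\gamma$, the eigenvalues of the holonomy have distinct moduli.
\item For each seam, the matrix of the parallel transport in the eigenbases at its two ends has no zero entry.
\end{itemize}
They hold for the $(n-1)$-th symmetric power of a Fuchsian representation. Indeed, the two axes joined by a seam are disjoint, so the $2\times2$ matrix of the seam has positive entries in suitable eigenbases; its symmetric powers then have positive entries too.

Each condition is implied by the non-vanishing of a real polynomial which is non-zero at this point. As $\chi$ is irreducible, both hold almost everywhere. They imply the hypotheses of Lemma~\ref{lem:pingpong}.

\smallskip
{\bf{Step 2.--}} Let $e(\rho)$ be the probability that $f^k_\omega\cdot\rho$ goes to infinity. By Step 1 and Proposition~\ref{pro:escape}, $e>0$ almost everywhere.

The invertible skew product on $\Gamma^\Z\times\chi$ preserves the product of $\mu^\Z$ with the volume. Consider its Hopf decomposition. For $j\geq 1$, let $B_j$ be the set of points of the $j$-th compact set of an exhaustion of $\chi$ at which $e\geq1/j$.

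Almost every point $(\omega,\rho)$ of the conservative part has $\rho\in B_j$ for some $j$, and its orbit returns to $B_j$ infinitely often. In particular it does not go to infinity. By L\'evy's zero-one law, $e(f_\omega^k\cdot\rho)$ then tends to $0$ almost surely, which contradicts the returns to $B_j$. So the conservative part is a null set.

The skew product is therefore dissipative. Almost every orbit visits each set of finite measure finitely many times, and so it leaves every compact subset of $\chi$. \qed

\end{document}
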